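\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title{A logarithmic lower bound for short sums in the Erd\H{o}s discrepancy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Erd\H{o}s \cite{Erdos} asked whether the sums $f(d)+f(2d)+\cdots+f(nd)$ are unbounded for every sequence $f\colon\mathbb{N}\to\{-1,1\}$, and suggested that they always grow at least logarithmically. Tao \cite{TaoEDP} proved that they are unbounded, even when the values of $f$ are unit vectors in a Hilbert space. McNamara \cite{McNamara} made this quantitative, producing sums of length at most $N$ and size $(\log\log N)^{1/484-o(1)}$. Logarithmic lower bounds are known for special sequences, such as completely multiplicative automatic sequences \cite{BCH}. See \cite{KMPT,KMT} for related results on modified Dirichlet characters and in function fields.

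Here we study the growth rate in terms of the length of the sum, allowing the sum to start anywhere along the progression. Put
\[
D_f(N):=\sup_{d\geq 1,\ m\geq 0}\ \max_{1\leq h\leq N}\ \Bigl|\sum_{j=m+1}^{m+h}f(jd)\Bigr|.
\]
Tao's theorem is equivalent to the assertion that $D_f(N)\to\infty$. We show that $D_f(N)$ grows at least at the rate suggested by Erd\H{o}s.

\begin{theorem}\label{thm:main}
Let $k\geq 1$ and let $f\colon\mathbb{N}\to\R^k$ satisfy $\inf_n|f(n)|>0$. Then there is a constant $c_f>0$ such that
\[
D_f(N)\geq c_f\log N\qquad\text{for all }N\geq 2.
\]
In particular this holds for every sequence of signs and every sequence of complex numbers of modulus one.
\end{theorem}

The order $\log N$ is best possible. Following Borwein, Choi and Coons \cite{BCC}, let $\chi$ be the non-principal character modulo $3$ and set $f(3^an)=\chi(n)$ for $3\nmid n$. This function is completely multiplicative. Among at most $N$ consecutive integers, those exactly divisible by $3^a$ contribute at most $1$ in absolute value, and at most one is divisible by a power of $3$ exceeding $N$. Hence $D_f(N)\leq\log N/\log 3+2$.

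The dimension must be finite. If $e_0,e_1,\ldots$ are orthonormal, then the sequence $f(3^an)=\chi(n)e_a$ of \cite{TaoEDP} has $D_f(N)\ll\sqrt{\log N}$. Thus mean square arguments that remain valid in Hilbert space, as those of \cite{TaoEDP} do, cannot give more than $\sqrt{\log N}$.

The proof runs as follows. Averaging over $d$ and $m$ turns $f$ into a stationary process. Unless $D_f(N)\gg_f\sqrt N$, this process has a non-zero random Fourier coefficient $c(\xi)$ at a rational frequency. This step adapts the averaging of \cite{TaoEDP} and Tao's entropy decrement argument \cite{TaoChowla}, in the spirit of \cite{FH,TT}. Invariance under dilations then shows that $A(q)=q\,\E|c(1/q)|$ does not decrease when $q$ is multiplied by one of its prime factors. If $A(q)>0$ for some $q$ with two distinct prime factors, Parseval's identity finishes the proof, in a variant of the final step of \cite{TaoEDP}. For prime powers we use a Riesz product, as Hal\'asz \cite{Halasz} did for irregularities of distribution. The higher order terms of this product are controlled because the law of $c(\xi)$ depends only on the denominator of $\xi$. In expectation they amount to a fixed proportion of the main term.

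The argument passes to a weak limit, so it gives neither a value for $c_f$ nor a bound for $m$ and $d$. In particular it does not decide Erd\H{o}s's original question about the growth of the sums with $m=0$.

\section{Notation}

We write $e(x)=e^{2\pi i x}$, and $\|x\|$ for the distance from $x$ to the nearest integer. The letters $p$, $p'$ and $\ell$ denote primes, and $\mathcal{P}_i$ is the set of primes in $(2^i,2^{i+1}]$. The order of $\xi\in\Q/\Z$ is its reduced denominator. We write $\widehat{\Z}=\varprojlim\Z/q\Z$, so that $e(\xi\theta)$ is defined for $\xi\in\Q/\Z$ and $\theta\in\widehat{\Z}$.

A point of the compact space $\Omega=[-1,1]^{\Z}\times\widehat{\Z}$ is written $((X_j)_j,\theta)$, and
\[
T\bigl((X_j)_j,\theta\bigr)=\bigl((X_{j+1})_j,\theta+1\bigr).
\]
Shannon entropy and mutual information are denoted by $\mathbf{H}$ and $\mathbf{I}$.

\section{Auxiliary lemmas}

\begin{lemma}[Vinogradov {\cite[Chapter~21]{IK}}]\label{lem:vin}
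For every irrational $\alpha$ we have $\sum_{p\in\mathcal{P}_i}e(p\alpha)=o(|\mathcal{P}_i|)$ as $i\to\infty$.
\end{lemma}

\begin{lemma}\label{lem:haar}
Under any $T$-invariant probability measure $\PP$ on $\Omega$, the variable $\theta$ is Haar distributed and independent of the $\sigma$-algebra of $T$-invariant events.
\end{lemma}

\begin{proof}
If $E$ is invariant, then the measure $S\mapsto\PP(E\cap\{\theta\in S\})$ on $\widehat{\Z}$ is invariant under translation by $1$. It therefore gives mass $\PP(E)/q$ to each residue class modulo $q$.
\end{proof}

\begin{lemma}[See \cite{XR}]\label{lem:info}
Let $Z$ and $\Theta$ be random variables taking finitely many values, and let $V>0$. Let $W$ be a real function such that $\E\exp(sW(z,\Theta))\leq\exp(s^2V/2)$ for all $z$ and all $s\in\R$. Then
\[
|\E W(Z,\Theta)|\leq\sqrt{2V\,\mathbf{I}(Z;\Theta)}.
\]
\end{lemma}

\begin{proof}
Let $\rho(z,t)=\PP(Z=z)\PP(\Theta=t)/\PP(Z=z,\Theta=t)$ on the support of $(Z,\Theta)$. By Jensen's inequality,
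\[
s\,\E W(Z,\Theta)-\mathbf{I}(Z;\Theta)=\E\log\bigl(e^{sW(Z,\Theta)}\rho(Z,\Theta)\bigr)\leq s^2V/2.
\]
Take $s=\E W(Z,\Theta)/V$.
\end{proof}

\begin{lemma}[Entropy decrement, after \cite{TaoChowla,TT}]\label{lem:entropy}
Let $\PP$ be a $T$-invariant probability measure on $\Omega$. Let $\Phi\colon[-1,1]^N\to\R$ be continuous and put $Y_p=\Phi(X_p,X_{2p},\ldots,X_{Np})$. Then
\[
\liminf_{i\to\infty}\ \frac{1}{|\mathcal{P}_i|}\Bigl|\sum_{p\in\mathcal{P}_i}\bigl(p\,\E[Y_p\mathbf{1}_{p\mid\theta}]-\E Y_p\bigr)\Bigr|=0.
\]
\end{lemma}

\begin{proof}
We may assume that $|\Phi|\leq1$. Rounding each $X_j$ to a fine enough grid changes every $Y_p$ by at most $\eps$, and so changes the average by at most $2\eps$. We may therefore also assume that the $X_j$ lie in a fixed finite set.

Let $L_i=2^{i+1}(N+1)$ and $Z_i=(X_1,\ldots,X_{L_i})$. Let $\theta_i=(\theta\bmod p)_{p\in\mathcal{P}_i}$ and $\theta_{<i}=(\theta_1,\ldots,\theta_{i-1})$. Put
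\[
h_i=\mathbf{H}(Z_i\mid\theta_{<i})/L_i,\qquad I_i=\mathbf{I}(Z_i;\theta_i).
\]
The word $Z_{i+1}$ consists of $Z_i$ and a shift of $Z_i$. Since $T$ permutes the values of $\theta_{<i+1}$, these two halves have the same entropy given $\theta_{<i+1}$. Hence
\[
h_{i+1}\leq\frac{\mathbf{H}(Z_i\mid\theta_{<i},\theta_i)}{L_i}
=h_i-\frac{\mathbf{I}(Z_i;\theta_i\mid\theta_{<i})}{L_i}\leq h_i-\frac{I_i}{L_i}.
\]
The last step uses the independence of $\theta_i$ and $\theta_{<i}$. Thus $\sum_i I_i/2^i<\infty$. As $|\mathcal{P}_i|\asymp2^i/i$ and $\sum_i1/i$ diverges,
\begin{equation}\label{eq:smallinfo}
\liminf_{i\to\infty}I_i/|\mathcal{P}_i|=0.
\end{equation}

Now set
\[
W(z,t)=\sum_{p\in\mathcal{P}_i}\sum_{j=1}^{p}\Phi(z_{j+p},\ldots,z_{j+Np})\Bigl(\mathbf{1}_{p\mid t+j}-\frac1p\Bigr).
\]
By $T$-invariance, $\E W(Z_i,\theta_i)$ is the sum over $p$ in the statement. For fixed $z$, the inner sums in $W(z,\theta_i)$ are independent and have mean zero, and each ranges over an interval of length at most $2$. By Hoeffding's lemma, the hypothesis of Lemma~\ref{lem:info} holds with $V=|\mathcal{P}_i|$. Therefore $|\E W(Z_i,\theta_i)|\leq\sqrt{2|\mathcal{P}_i|I_i}$, and \eqref{eq:smallinfo} completes the proof.
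\end{proof}

\section{Proof of Theorem \ref{thm:main}}

If $f$ is unbounded then $D_f(1)=\infty$. After rescaling we may therefore assume that $|f(n)|\leq1$ for all $n$. We write $D=D_f$ and $\delta=\inf_n|f(n)|^2/k$.

The first lemma replaces $f$ by a family of random periodic functions.

\begin{lemma}\label{lem:model}
Suppose that $D(N_0)^2<\delta N_0$ for some $N_0\geq1$. Then there are complex random variables $c(\xi)$, $\xi\in\Q/\Z$, with the following properties.
\begin{enumerate}
\item[\textup{(i)}] Almost surely, for every $Q\geq1$, the function
\[
F_Q(t)=\sum_{Q\xi=0}c(\xi)e(\xi t)\qquad(t\in\Z)
\]
takes values in $[-1,1]$ and satisfies $|F_Q(t+1)+\cdots+F_Q(t+h)|\leq D(h)$ for all $t$ and all $h\geq1$.
\item[\textup{(ii)}] For every $a\geq1$ and every $\xi$, the sum $\sum_{a\eta=\xi}c(\eta)$ has the same law as $c(\xi)$.
\item[\textup{(iii)}] The law of $c(\xi)$ depends only on the order of $\xi$.
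\item[\textup{(iv)}] We have $\E|c(\xi)|>0$ for some $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $M\geq2$ choose $d$ uniformly among the integers $\prod_{p\leq M}p^{\nu_p}$ with $0\leq\nu_p<M$. Independently choose $n\in\{1,\ldots,M\}$ with probability proportional to $1/n$. One of the $k$ coordinate functions of $f$, say $g$, satisfies $\E g(dn)^2\geq\delta$ for infinitely many $M$. Extend $g$ by zero to the non-positive integers, and set
\[
X_j=g(d(n+j)),\qquad\theta=n.
\]
Let $\PP$ be a weak limit of the resulting measures on $\Omega$ along a sequence of such $M$. Then $\E X_0^2\geq\delta$.

The total variation distance between the laws of $n$ and $n+1$ tends to zero, so $\PP$ is $T$-invariant. The closed condition $|X_1+\cdots+X_h|\leq D(h)$ survives in the limit. Hence, almost surely,
\begin{equation}\label{eq:blocks}
|X_{j+1}+\cdots+X_{j+h}|\leq D(h)\qquad(j\in\Z,\ h\geq1).
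\end{equation}
By Birkhoff's ergodic theorem, the limits
\[
c(\xi)=\lim_{H\to\infty}\frac1H\sum_{j=1}^{H}X_j\,e(-\xi(\theta+j))
\]
exist almost surely and are $T$-invariant.

\medskip
\noindent\textbf{Step 1.} \textit{Property \textup{(i)} holds.}

\smallskip
By orthogonality,
\[
F_Q(t)=\lim_{H\to\infty}\frac QH\sum_{\substack{1\leq j\leq H\\ \theta+j\equiv t\ (\mathrm{mod}\ Q)}}X_j,
\]
which lies in $[-1,1]$. Likewise $F_Q(t+1)+\cdots+F_Q(t+h)$ is a limit of averages of the sums in \eqref{eq:blocks}. This proves (i). By Parseval's identity for $F_Q$, with $Q$ running through the factorials, we also have
\begin{equation}\label{eq:bessel}
\sum_{\xi\in\Q/\Z}|c(\xi)|^2\leq1.
\end{equation}

\medskip
\noindent\textbf{Step 2.} \textit{Conditionally on $a\mid\theta$, the point $((X_{aj})_j,\theta/a)$ has law $\PP$. Moreover, \textup{(ii)} holds.}

\smallskip
Before passing to the limit, condition on $n=an'$. Then $X_{aj}=g(ad(n'+j))$, and the total variation distance between the law of $(ad,n')$ and the unconditioned law of $(d,n)$ tends to zero as $M\to\infty$. The set $\{a\mid\theta\}$ is open and closed, it has limiting measure $1/a$, and the map to $((X_{aj})_j,\theta/a)$ is continuous on it. The first assertion follows.

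For $y\in\widehat{\Z}$, the sum $\sum_{a\eta=\xi}e(-\eta y)$ equals $a\,e(-\xi\cdot(y/a))$ if $a\mid y$, and vanishes otherwise. So on the event $a\mid\theta$ we have
\[
\sum_{a\eta=\xi}c(\eta)=\lim_{H\to\infty}\frac1H\sum_{j=1}^{H}X_{aj}\,e(-\xi(\theta/a+j)).
\]
By the first assertion, the conditional law of the right-hand side is the law of $c(\xi)$. The left-hand side is $T$-invariant, so by Lemma~\ref{lem:haar} the conditioning does not change its law. This proves (ii).

\medskip
\noindent\textbf{Step 3.} \textit{Property \textup{(iii)} holds.}

\smallskip
Let $\xi$ and $\xi'$ have order $q$, and write $\xi=u\xi'$ with $(u,q)=1$. For a prime $\ell\equiv u\pmod q$, property (ii) says that $c(\xi)$ has the same law as
\[
c(\xi')+E_\ell,\qquad\text{where }E_\ell=\sum_{b=1}^{\ell-1}c(\xi'+b/\ell).
\]
The frequencies $\xi'+b/\ell$ are distinct as $(\ell,b)$ varies. By the Cauchy--Schwarz inequality and \eqref{eq:bessel},
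\[
\sum_{\ell\equiv u\ (\mathrm{mod}\ q)}\frac{\E|E_\ell|^2}{\ell}\leq1.
\]
The sum of $1/\ell$ over these primes diverges, so $\E|E_\ell|^2\to0$ along a subsequence. Hence $c(\xi)$ and $c(\xi')$ have the same law.

\medskip
\noindent\textbf{Step 4.} \textit{Property \textup{(iv)} holds.}

\smallskip
Let $\sigma$ be the spectral measure of the process, that is, the positive measure on $\R/\Z$ with $\int e(h\alpha)\,d\sigma(\alpha)=\E X_0X_h$ for all $h$. Its total mass is at least $\delta$. For rational $\xi$, dominated convergence gives
\[
\E|c(\xi)|^2=\lim_{H\to\infty}\int\Bigl|\frac1H\sum_{j=1}^He(j(\alpha-\xi))\Bigr|^2d\sigma(\alpha)=\sigma(\{\xi\}).
\]
It thus suffices to show that the irrationals have $\sigma$-measure less than $\delta$.

Put
\[
Y_p=\frac1{N_0}\Bigl(\sum_{j=1}^{N_0}X_{pj}\Bigr)^2,\qquad K(\alpha)=\frac1{N_0}\Bigl|\sum_{j=1}^{N_0}e(j\alpha)\Bigr|^2.
\]
By Step~2 and \eqref{eq:blocks}, we have $p\,\E[Y_p\mathbf{1}_{p\mid\theta}]\leq D(N_0)^2/N_0$. On the other hand $\E Y_p=\int K(p\alpha)\,d\sigma(\alpha)$. The trigonometric polynomial $K$ is non-negative and has constant term $1$. By Lemma~\ref{lem:vin}, the average of $K(p\alpha)$ over $p\in\mathcal{P}_i$ tends to $1$ for each irrational $\alpha$. Fatou's lemma and Lemma~\ref{lem:entropy} now give
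\[
\sigma\bigl((\R\setminus\Q)/\Z\bigr)\leq\liminf_{i\to\infty}\frac1{|\mathcal{P}_i|}\sum_{p\in\mathcal{P}_i}\E Y_p\leq\frac{D(N_0)^2}{N_0}<\delta.\qedhere
\]
\end{proof}

In the next two lemmas the $c(\xi)$ are as in Lemma~\ref{lem:model}, and
\[
A(q):=q\,\E|c(1/q)|.
\]
By (iii), $\E|c(\xi)|=A(q)/q$ for every $\xi$ of order $q$. Taking $Q=1$ in (i) shows that, almost surely,
\begin{equation}\label{eq:mean}
|c(0)|\leq D(N)/N\qquad(N\geq1).
\end{equation}

\begin{lemma}\label{lem:square}
If $p\mid q$ then $A(q)\leq A(pq)$. Moreover, for every $N\geq2$,
\[
\sum_{2\leq q\leq N}A(q)^2\leq4\pi^2D(N)^2.
\]
\end{lemma}

\begin{proof}
If $p\mid q$, then all $p$ solutions of $p\eta=1/q$ have order $pq$. By (ii) and the triangle inequality, $\E|c(1/q)|\leq p\cdot A(pq)/(pq)$. This is the first claim.

Apply Parseval's identity to $t\mapsto F_Q(t+1)+\cdots+F_Q(t+h)$ with $Q=N!$, and keep only the frequencies $1/q$. For $1\leq h\leq N$ this gives
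\[
\sum_{2\leq q\leq N}|c(1/q)|^2\,\frac{\sin^2(\pi h/q)}{\sin^2(\pi/q)}\leq D(N)^2.
\]
The average of $\sin^2(\pi h/q)$ over a complete period is $1/2$, and complete periods cover at least half of $\{1,\ldots,N\}$. So its average over $1\leq h\leq N$ is at least $1/4$. Also $\sin(\pi/q)\leq\pi/q$. The second claim follows on averaging over $h$, taking expectations, and using $A(q)^2\leq q^2\,\E|c(1/q)|^2$.
\end{proof}

Along the powers of a single prime, Lemma~\ref{lem:square} yields only $D(N)\gg\sqrt{\log N}$. The next lemma bounds the sum of the $A(p^j)$ themselves.

\begin{lemma}\label{lem:riesz}
For every prime $p$ and every $J\geq2$,
\[
\sum_{j=2}^{J}A(p^j)\leq84\,D(p^J).
\]
\end{lemma}

\begin{proof}
Let $Q=p^J$. For $\xi\neq0$ put $b(\xi)=c(\xi)/(e(\xi)-1)$, and let
\[
B(t)=\sum_{Q\xi=0,\ \xi\neq0}b(\xi)e(\xi t).
\]
This is a real $Q$-periodic function of mean zero, and $B(t+1)-B(t)=F_Q(t)-c(0)$. By (i) and \eqref{eq:mean}, we have $|B(t+h)-B(t)|\leq2D(Q)$ for $1\leq h\leq Q$. Averaging over $h$ gives
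\begin{equation}\label{eq:B}
|B(t)|\leq2D(Q)\qquad(t\in\Z).
\end{equation}
Since $4\|\xi\|\leq|e(\xi)-1|\leq2\pi\|\xi\|$, we have
\begin{equation}\label{eq:b}
\E|b(p^{-j})|\geq\frac{A(p^j)}{2\pi},\qquad
\E|b(\xi)|\leq\frac{A(p^j)}{4p^j\|\xi\|}\quad\text{for all $\xi$ of order $p^j$}.
\end{equation}

Let $\mathcal{J}$ be the intersection of $\{2,\ldots,J\}$ with a residue class modulo $3$. For $j\in\mathcal{J}$ let $\phi_j$ be an argument of $b(p^{-j})$, and form the Riesz product
\[
R(t)=\prod_{j\in\mathcal{J}}\Bigl(1+\cos\Bigl(\frac{2\pi t}{p^j}+\phi_j\Bigr)\Bigr)
=\sum_{\eps\in\{-1,0,1\}^{\mathcal{J}}}2^{-|\eps|}\exp\Bigl(i\sum_j\eps_j\phi_j\Bigr)e(\xi_\eps t).
\]
Here $|\eps|$ is the number of non-zero entries of $\eps$, and $\xi_\eps=\sum_j\eps_jp^{-j}$. Suppose that $\eps\neq0$, and let $r$ and $j$ be the least and greatest indices in its support. Then
\begin{equation}\label{eq:freq}
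\xi_\eps\text{ has order }p^j,\qquad\|\xi_\eps\|\geq\tfrac12p^{-r}.
\end{equation}
Indeed, $p^j\xi_\eps$ is an integer congruent to $\pm1$ modulo $p$. Also, the indices are at least $2$ and are spaced at least $3$ apart, so that $\frac67p^{-r}\leq|\xi_\eps|\leq\frac87p^{-r}<\frac12$.

In particular $\xi_\eps\neq0$ in $\Q/\Z$ when $\eps\neq0$. Thus $R$ is non-negative with mean $1$ modulo $Q$, and by \eqref{eq:B} the mean of $BR$ is at most $2D(Q)$. In this mean the term $\eps=0$ contributes nothing. By the choice of the $\phi_j$, the terms with $|\eps|=1$ contribute $\sum_{j\in\mathcal{J}}|b(p^{-j})|$. Therefore
\begin{equation}\label{eq:riesz}
\sum_{j\in\mathcal{J}}|b(p^{-j})|\leq2D(Q)+\sum_{|\eps|\geq2}2^{-|\eps|}|b(\xi_\eps)|.
\end{equation}
The random phases do not appear in \eqref{eq:riesz}, and the frequencies $\xi_\eps$ are deterministic.

We group the terms on the right according to the extreme indices $j$ and $r=j-3\nu$, where $\nu\geq1$. There are $\nu-1$ elements of $\mathcal{J}$ strictly between these, so the weights $2^{-|\eps|}$ in such a group add up to $2^{\nu-1}$. By \eqref{eq:b} and \eqref{eq:freq}, each term of the group satisfies
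\[
\E|b(\xi_\eps)|\leq\tfrac12A(p^j)\,p^{-3\nu}\leq\tfrac12A(p^j)\,8^{-\nu}.
\]
Taking expectations in \eqref{eq:riesz}, we obtain
\[
\frac1{2\pi}\sum_{j\in\mathcal{J}}A(p^j)\leq2D(Q)+\sum_{j\in\mathcal{J}}A(p^j)\sum_{\nu\geq1}\frac{2^{\nu-1}}{2\cdot8^{\nu}}
=2D(Q)+\frac1{12}\sum_{j\in\mathcal{J}}A(p^j).
\]
As $\frac1{2\pi}-\frac1{12}>\frac1{14}$, it follows that $\sum_{j\in\mathcal{J}}A(p^j)\leq28D(Q)$. Adding the three residue classes proves the lemma.
\end{proof}

It remains to combine these estimates.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $D(N)\geq\inf_n|f(n)|>0$, it is enough to treat $N$ that are large in terms of $f$. If $D(N)^2\geq\delta N$ for all $N$, we are done. Otherwise Lemma~\ref{lem:model} applies, and by (iii) and (iv) we may fix $q\geq1$ with $A(q)>0$.

\medskip
\noindent\textbf{Case $q=1$.}
By \eqref{eq:mean} we have $D(N)\geq A(1)N$.

\medskip
\noindent\textbf{Case $q=p^s$ with $s\geq1$.}
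By Lemma~\ref{lem:square}, $A(p^j)\geq A(q)$ for all $j\geq s$. Lemma~\ref{lem:riesz} with $J=\lfloor\log N/\log p\rfloor$ gives
\[
84\,D(N)\geq\sum_{s<j\leq J}A(p^j)\geq(J-s)A(q)\gg_f\log N.
\]

\medskip
\noindent\textbf{Case $pp'\mid q$ with $p\neq p'$.}
By Lemma~\ref{lem:square}, $A(qp^i{p'}^{j})\geq A(q)$ for all $i,j\geq0$. For large $N$ there are $\gg_q(\log N)^2$ distinct integers of this form up to $N$. The second part of Lemma~\ref{lem:square} therefore gives
\[
D(N)^2\gg_qA(q)^2(\log N)^2.
\]

\medskip
In each case $D(N)\gg_f\log N$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCH} J.~P. Bell, M. Coons and K.~G. Hare, \emph{The minimal growth of a $k$-regular sequence}, Bull. Aust. Math. Soc. \textbf{90} (2014).

\bibitem{BCC} P. Borwein, S.~K.~K. Choi and M. Coons, \emph{Completely multiplicative functions taking values in $\{-1,1\}$}, Trans. Amer. Math. Soc. \textbf{362} (2010), 6279--6291.

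\bibitem{Erdos} P. Erd\H{o}s, \emph{Some unsolved problems}, Michigan Math. J. \textbf{4} (1957), 291--300.

\bibitem{FH} N. Frantzikinakis and B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. (2) \textbf{187} (2018), 869--931.

\bibitem{Halasz} G. Hal\'asz, \emph{On Roth's method in the theory of irregularities of point distributions}, in Recent Progress in Analytic Number Theory, Vol.~2, Academic Press, 1981, 79--94.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{KMPT} O. Klurman, A.~P. Mangerel, C. Pohoata and J. Ter\"av\"ainen, \emph{Multiplicative functions that are close to their mean}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem{KMT} O. Klurman, A.~P. Mangerel and J. Ter\"av\"ainen, \emph{Beyond the Erd\H{o}s discrepancy problem in function fields}, arXiv:2202.10370.

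\bibitem{McNamara} R. McNamara, \emph{Dynamical methods for the Sarnak and Chowla conjectures}, Ph.D. thesis, UCLA, 2021.

\bibitem{TaoEDP} T. Tao, \emph{The Erd\H{o}s discrepancy problem}, Discrete Anal. (2016), Paper No.~1.

\bibitem{TaoChowla} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures}, Duke Math. J. \textbf{168} (2019), 1977--2027.

\bibitem{XR} A. Xu and M. Raginsky, \emph{Information-theoretic analysis of generalization capability of learning algorithms}, Advances in Neural Information Processing Systems \textbf{30} (2017).

\end{thebibliography}

\end{document}
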